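# Non-abelian finiteness theorems for rigid analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Zariski open subset of a proper rigid space over $\mathbf C_p$ has only finitely many finite étale covers of each degree. We also prove that non-abelian étale $H^1$, and with it the fundamental group, is locally constant in smooth proper families with normal crossings boundary. For smooth proper spaces with projective reduction, we bound the number of generators of a finite quotient of the fundamental group in terms of the Frattini length of its Sylow $p$-subgroup. No algebraicity or tameness is assumed.

## 1. Introduction

Let $C$ be a complete algebraically closed extension of $\mathbf Q_p$. For a connected rigid space $U$, let $\pi_1(U)$ be the profinite group classifying its finite étale covers. For a finite group $G$, let $H^1(U,G)$ be the set of isomorphism classes of étale $G$-torsors. When $U$ is the complement of a normal crossings divisor in a smooth space, $\pi_1(U)$ is the Kummer étale fundamental group of Diao, Lan, Liu and Zhu [DLLZ].

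### What was known

- If $U$ is an algebraic variety over $C$, then $\pi_1(U)$ is finitely presented, by Lütkebohmert's Riemann existence theorem [Lüt] and comparison with complex topology.
- Scholze [Sch13] proved that $\mathbf F_p$-local systems on a smooth proper rigid space over $C$ have finite cohomology. This was extended to smooth Zariski open subsets of proper spaces in [DLLZ, Thm. 6.2.1, Cor. 6.2.3]. Local constancy in smooth proper families is [SW, Thm. 10.5.1].
- Achinger, Hübner, Lara and Stix [AHLS] proved that the *tame* fundamental group of a quasi-compact, quasi-separated rigid space over $C$ is finitely generated.

The paper [AHLS] records as open a question of Zavyalov: is the full group $\pi_1(X)$ finitely generated when $X$ is smooth and proper over $C$? The obstacle is wild ramification along the special fibre.

Finiteness of abelian $H^1$ controls only solvable covers. For example, an infinite product of copies of $A_5$ has finite $H^1$ with every finite coefficient module. To my knowledge it was not even known that $X$ has finitely many covers of a given degree.

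### New results

**Theorem A.** *Let $U$ be a Zariski open subset of a proper rigid space over $C$, or over a finite extension of $\mathbf Q_p$. Then $H^1(U,G)$ is finite for every finite group $G$. Equivalently, $U$ has finitely many finite étale covers of each degree.*

So for connected $U$, the group $\pi_1(U)$ has finitely many open subgroups of each index. It is therefore Hopfian and determined by its finite quotients [FJ, §16.10].

**Theorem B.** *Let $S$ be an affinoid over a complete non-archimedean field $k\supset\mathbf Q_p$. Let $X\to S$ be smooth and proper with geometrically connected fibres. Let $D\subset X$ be a relative strict normal crossings divisor, and put $X^\circ=X-D$.*

1. *Let $G$ be a finite group. Every point of $S$ has an étale neighbourhood $S'$, with $G$-torsors $T_1,\dots,T_h$ on $X^\circ_{S'}$, such that for every geometric point $s$ of $S'$, each $G$-torsor on $X^\circ_s$ is isomorphic to exactly one $T_{i,s}$.*
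2. *If $S$ is connected, the groups $\pi_1(X_s^\circ)$ are isomorphic for all geometric points $s$ of $S$.*

In particular, Zavyalov's question has a positive answer for every $X$ that deforms to an algebraic variety.

For a finite group $G$, let $\delta(G)$ be the Frattini length of a Sylow $p$-subgroup $P$. This is the least $a$ with $\Phi^a(P)=1$, where $\Phi(P)=P^p[P,P]$. Let $O_p(G)$ be the largest normal $p$-subgroup of $G$.

Following [Li, HL], we say that $X$ has *projective reduction* if some formal model has projective special fibre. This is a $p$-adic analogue of the Kähler condition, and it does not imply algebraicity.

**Theorem C.** *Let $X$ be a connected smooth proper rigid space of dimension $d$ over $C$, with projective reduction. There is a constant $c_X$ such that every finite quotient $G$ of $\pi_1(X)$ is generated by at most*
$$c_X\,p^{\,2d\,\delta(G/O_p(G))}$$
*elements. Consequently:*

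1. *For each $a$, the largest quotient of $\pi_1(X)$ whose finite quotients all satisfy $\delta(G/O_p(G))\le a$ is finitely generated.*
2. *$X$ has at most $(n!)^{c_Xn^{2d}}$ étale covers of degree $n$.*

I do not prove that $\pi_1(X)$ itself is finitely generated. For $X$ with projective reduction, what is missing is to remove the dependence on $\delta$ from Theorem C.

### Method

A $G$-torsor splits on polydiscs of a radius depending only on $G$ (§3). Using perfectoid covers, we turn this into a uniform corona theorem for all $G$-covers of a chart. It follows that all these covers are pulled back from one fixed *affinoid* (§4).

Maps to an affinoid can be approximated by polynomials on smaller charts, as in the Cartan–Serre method used in [Kie, Sch13, DLLZ] and in the Montel theorem of [FKT]. This puts all $G$-torsors in one quasi-compact family, and properness makes the family locally constant (§§5–6).

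Theorem C is proved independently in §§7–8. The space $X$ may contain no proper curve. We construct proper curves that map to it modulo $p^N$, and show that torsors can be pulled back to them.

## 2. Conventions and quoted results

The letter $L$ always denotes a complete algebraically closed extension of $\mathbf Q_p$. A geometric point is a point with values in some $L$. We write $\kappa$ for the residue field of the ground field.

Rigid spaces are separated. The words *point*, *open*, *compact* and *neighbourhood* refer to the Berkovich space, and $\mathrm{Int}(V/S)$ is the relative interior. The words *smooth* and *étale* have their rigid meaning. A smooth morphism without boundary is open. An étale morphism without boundary is finite étale locally on source and target [Ber, §3].

We write $\|\cdot\|$ for the supremum norm and $\mathcal O(V)^\circ$ for its unit ball. The closed polydisc is $\mathbf B^d(x,r)$, the unit polydisc is $\mathbf B^d$, and the unit torus is $\mathbf T^d$.

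**(F1) Continuity** [Sch12, Lem. 7.5(i)]. Let $A$ be the uniform completion of a filtered colimit of affinoid algebras $A_i$. Then the category of finite étale $A$-algebras is the colimit of the corresponding categories for the $A_i$.

We use this in two situations. Covers and their morphisms extend from a Zariski closed subspace of $\mathbf B^n$ to a neighbourhood in $\mathbf A^n$. They also extend from a geometric fibre of a map of affinoids to an étale neighbourhood in the base.

**(F2) Reduced models.** Let $Y$ be a reduced $L$-affinoid. Then $\mathcal O(Y)^\circ$ is topologically of finite presentation over $\mathcal O_L$. Its reduction $\bar Y$ is reduced, and has pure dimension $d$ if $Y$ does. Finite maps induce finite maps on reductions [BGR, §§6.3–6.4].

In families we use the reduced fibre theorem [BLR, Thm. 2.1]. Let $V\to S$ be a smooth map of affinoids. After passing to a finite étale covering family of affinoids over $S$, it has a flat formal model $\mathrm{Spf}\,B\to\mathrm{Spf}\,R$ with geometrically reduced fibres. Here "finite" refers to the number of members of the family.

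**(F3) Toric towers** [Sch13, Lem. 4.5], [Sch12, Thm. 6.3]. A *toric chart* of an $L$-affinoid $W$ is a map $t:W\to\mathbf T^d$ that is a composition of rational embeddings and finite étale maps. Let $W_n$ be obtained by adjoining $p^n$-th roots of $t_1,\dots,t_d$. Then the $p$-adic completion of $\varinjlim\mathcal O(W_n)^\circ$ is $R^\circ$ for a perfectoid $L$-algebra $R$. On $W_\infty=\mathrm{Spa}(R,R^\circ)$, the groups $H^i(W_\infty,\mathcal O^+)$ are almost zero for $i>0$.

**(F4) Abhyankar's lemma** [DLLZ, Prop. 4.2.1, Lems. 4.2.2–4.2.3]. Let $V$ be smooth over $L$, with strict normal crossings divisor $z_1\cdots z_\nu=0$, where each $z_i=0$ is smooth. Take a finite étale cover of degree $n$ of the complement. After adjoining $n!$-th roots of the $z_i$, it extends uniquely to a finite étale cover across the divisor.

## 3. Splitting on small polydiscs

The next lemma is a variant of results of Dwork–Robba [DR] and Lütkebohmert [Lüt]. We need the stated dependence on $G$. The end of the proof is Dwork's transfer argument. Write $\partial^{[\alpha]}=\partial^\alpha/\alpha!$.

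**Lemma 3.1.** *Let $r\in|L^\times|$ and $a=\delta(G)$. Every $G$-torsor $Y$ on $\mathbf B^d(x,r)$ over $L$ is trivial on $\mathbf B^d(x,|p|^{2a+2}r)$.*

*Proof.* We may take $x=0$ and $r=1$. Let $K$ be the completed residue field of the Gauss point $\eta$. Let $L'$ be its completed algebraic closure, and $\tau\in\mathbf B^d(L')$ the tautological point.

If $f\in L\langle T\rangle$ has norm $1$, then $|f(\tau)|=1$ and $f(\tau+ph)\equiv f(\tau)\pmod p$. So $f\mapsto f(\tau+ph)$ extends to an isometric homomorphism
$$\iota:K\to L'\langle h\rangle=\mathcal O(\mathbf B^d(\tau,|p|)),$$
with $\iota(c)\equiv c \pmod p$ for $c\in\mathcal O_K$.

The value group of $K$ is divisible, so its inertia group is pro-$p$. Hence, over some finite unramified extension $K_1/K$, the torsor $Y_\eta$ is induced from a $p$-subgroup $P\subset G$. Since $\mathcal O_{K_1}$ is étale over $\mathcal O_K$, the map $\iota$ extends to $K_1$. Thus the restriction of $Y$ to $\mathbf B^d(\tau,|p|)$ is induced from a $P$-torsor.

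A $\mu_p$-torsor on a polydisc is given by a $p$-th root of a unit $c(1+g)$, where $\|g\|<1$ and $g$ vanishes at the centre. After multiplying the radius by $|p|^2$, we have $\|g\|<|p|^2\le|p|^{p/(p-1)}$. The unit is then a $p$-th power.

So each such shrinking reduces the structure group to its Frattini subgroup. Therefore $Y$ is trivial on $\mathbf B^d(\tau,\rho)$, where $\rho=|p|^{2a+1}$.

The supremum norm of a function on $Y$ is attained above $\eta$, as one sees from its characteristic polynomial. Cauchy's inequality on the sheets over $\mathbf B^d(\tau,\rho)$ now gives
$$\|\partial^{[\alpha]}b\|\le\rho^{-|\alpha|}\|b\|\qquad(b\in\mathcal O(Y)).$$
Choose $y\in Y(L)$ above $0$. The Taylor homomorphism $b\mapsto\sum_\alpha(\partial^{[\alpha]}b)(y)\,T^\alpha$ converges on $\mathbf B^d(0,|p|\rho)$, and defines a section of $Y$ there. ∎

Say that an étale map $t:W\to\mathbf A^d_L$ from an affinoid has *radius $\ge r$* if through every $w\in W(L)$ there is a section of $t$ over $\mathbf B^d(t(w),r)$. In that case Cauchy's inequality gives
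$$\|\partial^{[\alpha]}b\|\le r^{-|\alpha|}\|b\|\qquad(b\in\mathcal O(W)).\tag{1}$$

**Corollary 3.2.** *If $W$ has radius $\ge r$, then every $G$-torsor over $W$ has radius $\ge|p|^{2\delta(G)+2}r$.* ∎

## 4. An affinoid classifying space

In the next two lemmas, $W$ is an $L$-affinoid with a toric chart $t:W\to\mathbf T^d$ of radius $\ge r=|p|^e$, where $e\ge1$ is an integer. The constants depend only on $d$ and $e$.

**Lemma 4.1.** *Let $q=p^n$ and $u_i=t_i^{1/q}$. Write $F\in\mathcal O(W_n)$ as $F=\sum_\alpha u^\alpha b_\alpha$, with $\alpha\in\{0,\dots,q-1\}^d$ and $b_\alpha\in\mathcal O(W)$. Then $\|b_\alpha\|\le r^{-d}\|F\|$.*

*Proof.* First consider one variable. Let $|t_0|=1$, and let $F$ be analytic on $\Delta=\{|u^q-t_0|\le r\}$. We claim that
$$\Big|\frac1q\sum_{u^q=t_0}F(u)\Big|\le r^{-1}\|F\|.\tag{2}$$

The average on the left is the sum of the residues of $u^{q-1}F\,du/(u^q-t_0)$. The set $\Delta$ is a finite disjoint union of closed discs of radius $<1$, each mapping onto $\mathbf B^1(t_0,r)$.

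On one of these discs write $u=u_0+\sigma z$ with $|z|\le1$. By Weierstrass preparation, $u^q-t_0=vP(z)$, where $v$ is a unit of constant absolute value $r$ and $P$ is monic with integral coefficients. By Weierstrass division,
$$\sigma u^{q-1}F/v=QP+R,\qquad \deg R<\deg P,\quad \|R\|\le r^{-1}\|F\|.$$
The sum of the residues in this disc is the coefficient of $z^{\deg P-1}$ in $R$. This proves (2).

Now let $w\in W(L)$. Then
$$b_\alpha(w)=q^{-d}\sum_{u^q=t(w)}u^{-\alpha}F(w,u).$$
The section of $t$ through $w$ makes $u^{-\alpha}F$ a function of norm at most $\|F\|$ on $\prod_i\{|u_i^q-t_i(w)|\le r\}$. Apply (2) in each variable in turn. ∎

**Lemma 4.2.** *Put $\lambda=p^{ed+1}$.*

1. *If $w\ne w'$ lie in $W(L)$ and $t(w)=t(w')$, then some $b\in\mathcal O(W)^\circ$ satisfies $|b(w)-b(w')|\ge|\lambda|$.*
2. *Suppose $g_0,\dots,g_d\in\mathcal O(W)^\circ$ satisfy $\max_i|g_i(w)|\ge|\lambda|$ for all $w\in W(L)$. Then $\lambda^{d+3}\in(g_0,\dots,g_d)\,\mathcal O(W)^\circ$.*

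*Proof.* (1) Lift $w,w'$ to $L$-points $w_\infty,w'_\infty$ of $W_\infty$, using the same roots of the $t_i$. Their tilts are distinct $L^\flat$-points. So some $f\in R^{\flat\circ}$ vanishes at the first and not at the second.

For large $j$, the element $(f^{1/p^j})^\sharp\in R^\circ$ vanishes at $w_\infty$ and has absolute value $>|p|$ at $w'_\infty$. Approximate it modulo $p$ by some $F=\sum u^\alpha b_\alpha\in\mathcal O(W_n)^\circ$.

Each $u^\alpha$ takes the same unit value at both points. Hence $|b_\alpha(w)-b_\alpha(w')|>|p|$ for some $\alpha$. By Lemma 4.1 we may take $b=p^{ed}b_\alpha$.

(2) We use the Koszul complex, as in Hörmander's approach to the corona problem [Hör]. Let $\mathcal K$ be the Koszul complex of $g_0,\dots,g_d$ over the sheaf $\mathcal O^+$ on $W_\infty$. It has $d+2$ terms.

The rational subsets $\{|g_i|\ge|\lambda|\}$ cover $W_\infty$. On the $i$-th one, $\lambda\in g_i\mathcal O^+$, so multiplication by $\lambda$ on $\mathcal K$ is null-homotopic. Thus $\lambda$ kills the cohomology sheaves of $\mathcal K$, and $\lambda^{d+2}$ kills its hypercohomology.

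By (F3), $\mathbb H^0(W_\infty,\mathcal K)$ is almost isomorphic to $R^\circ/(g_0,\dots,g_d)$. Hence $p\lambda^{d+2}=\sum a_ig_i$ with $a_i\in R^\circ$.

Approximate the $a_i$ modulo $p^2\lambda^{d+2}$ by elements $a_i'\in\mathcal O(W_n)^\circ$. Then $\sum a_i'g_i=p\lambda^{d+2}(1+ph)$ with $h\in\mathcal O(W_n)^\circ$. Divide by the unit $1+ph$, take the components with $\alpha=0$, and multiply by $p^{ed}$. By Lemma 4.1, the resulting coefficients lie in $\mathcal O(W)^\circ$. ∎

**Proposition 4.3.** *Given $G$, $d$ and $e$, there is an affinoid $E$ over $\mathbf Q_p$ with a free $G$-action and the following property. For every $L$ and every $L$-affinoid $W$ with a toric chart $W\to\mathbf T^d$ of radius $\ge|p|^e$, each $G$-torsor $Y\to W$ admits a $G$-equivariant map $Y\to E_L$.*

*Proof.* By Corollary 3.2, $Y$ has a toric chart of radius $\ge|p|^{e'}$, where $e'=e+2\delta(G)+2$. Put $\lambda=p^{e'd+1}$.

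Let $z=(z_1,\dots,z_M)$ topologically generate the $\mathcal O_L$-algebra $\mathcal O(Y)^\circ$. Polynomials over $\mathcal O_L$ are $1$-Lipschitz on the unit polydisc. So Lemma 4.2(1) gives
$$\max_j|z_j(y)-z_j(gy)|\ge|\lambda|\qquad(y\in Y(L),\ 1\neq g\in G).$$

For each $g\neq1$, consider the map $Y\to\mathbf P^{M-1}$ given by $y\mapsto[z(y)-z(gy)]$. The reductions of its values on $Y(L)$ lie in a subvariety of $\mathbf P^{M-1}_\kappa$ of dimension $\le d$. Indeed, on the rational subdomain where a given coordinate is largest, these reductions factor through the reduction of that subdomain.

Choose $d+1$ linear forms over $\kappa$ with no common zero on these finitely many subvarieties. Lift them to $\mathcal O_L$ and apply them to $z$. We obtain $b_0,\dots,b_d\in\mathcal O(Y)^\circ$ with
$$\max_i|b_i(y)-b_i(gy)|\ge|\lambda|\qquad(y\in Y(L),\ g\ne1).$$
By Lemma 4.2(2), there are $a_{i,g}\in\mathcal O(Y)^\circ$ with $\sum_ia_{i,g}\,(b_i-b_i\circ g)=\lambda^{d+3}$.

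Consider the unit polydisc with coordinates $x_{i,h}$ and $w_{i,g,h}$, for $0\le i\le d$, $h\in G$ and $g\neq 1$. Let $E$ be the closed subspace defined by
$$\sum_iw_{i,g,h}\,(x_{i,h}-x_{i,gh})=\lambda^{d+3}\qquad(h\in G,\ g\ne1).$$
An element $\gamma\in G$ acts by replacing the index $h$ with $h\gamma$. If $\gamma\ne1$, the equation with $(g,h)=(\gamma,1)$ shows that $\gamma$ has no fixed point. The required map is given by $x_{i,h}=b_i(hy)$ and $w_{i,g,h}=a_{i,g}(hy)$. ∎

## 5. Families

In §§5–6 we use the notation of Theorem B. We may assume that $S$ is connected. Let $d$ be the relative dimension, write $D=D_1\cup\dots\cup D_\nu$ with each $D_i$ smooth over $S$, and put $m=|G|!$.

### Root charts

Let $V\subset X$ be an affinoid subdomain on which each $D_i$ has an equation $z_i$. Adjoining $m$-th roots of the $z_i$ gives an affinoid $V^{1/m}$, finite flat over $V$ and smooth over $S$.

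For a second choice $(V',z')$, define $V^{1/m}\times_{\mathcal X}V'^{1/m}$ by adjoining $m$-th roots of the units $z_i/z_i'$ to $V^{1/m}|_{V\cap V'}$. This is the fibre product in the Kummer étale site of [DLLZ]. It is étale over both factors and finite over $V^{1/m}\times_SV'^{1/m}$.

These spaces form an étale groupoid, which presents the root stack $\mathcal X$. A finite étale cover of $\mathcal X$ is a descent datum for this groupoid. By (F4) and normality, for every geometric point $s$ restriction gives a bijection
$$H^1(\mathcal X_s,G)\xrightarrow{\ \sim\ }H^1(X^\circ_s,G),\tag{3}$$
and it preserves connectedness. If $D$ is empty, $\mathcal X$ is just $X$.

**Lemma 5.1 (rigidity).** *Let $P$ be an affinoid, over $k$ or an extension of $k$, with a map to $S$. Let $T,T'$ be $G$-torsors on $\mathcal X_P$. For a geometric point $c$ of $P$, the conditions "$T_c\cong T'_c$" and "$T_c$ is connected" depend only on the connected component of $P$ containing $c$.*

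*Proof.* Let $W\to\mathcal X_P$ be finite étale. Taking $\mu_m^\nu$-invariants on each root chart gives a space $\underline W$ finite over $X_P$. The invariants form a direct summand, compatibly with base change. So $\underline W\to P$ is proper and flat with geometrically reduced fibres.

Its Stein factorization $\underline W\to P'\to P$ therefore has $P'$ finite étale over $P$, and commutes with passage to geometric fibres. The proof is that of [EGA, 7.8.6–7.8.10]. It applies because, by Kiehl's theorem [Kie], the Čech complex of a finite affinoid covering is a bounded complex of flat $\mathcal O(P)$-modules with finitely generated cohomology. Non-classical points are handled by extending the ground field.

Thus the points of $P'_c$ are the connected components of $W_c$. Taking $W=T$ proves the claim about connectedness.

Now take $W=\mathrm{Isom}(T,T')$. The map $W\to\mathcal X_{P'}$ is finite étale. Its degree is a locally constant function on $P'$, because the fibres of $X\to S$ are connected. We have $T_c\cong T'_c$ exactly when this degree is $1$ at some point of $P'_c$. The image in $P$ of an open and closed subset of $P'$ is open and closed. ∎

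For charts $V_i$, write $V_{ij}=V_i\times_{\mathcal X}V_j$, and similarly $V_{ijl}$. We use the same notation for subsets of the charts.

**Lemma 5.2.** *There are finitely many affinoid subdomains $V_i$ of root charts, and subsets $U_i\subset\Omega_i\subset U_i'\subset\mathrm{Int}(V_i/S)$, with the following properties.*

1. *The $U_i$ and $U'_i$ are affinoid subdomains, the $\Omega_i$ are open, and the $U_i$ cover $\mathcal X$.*
2. *There is an $e$ such that every geometric fibre $V_{i,s}$ has a toric chart of radius $\ge|p|^e$.*

*Moreover $U'_{ij}\subset\mathrm{Int}(V_{ij}/S)$, and $\Omega_i,\Omega_{ij},\Omega_{ijl}$ are smooth without boundary over $S$.*

*Proof.* Let $x\in X$. Choose an affinoid neighbourhood $V$ as above, and $\tilde x\in V^{1/m}$ over $x$. Since $X\to S$ is proper, $\tilde x\in\mathrm{Int}(V^{1/m}/S)$.

Choose relative étale coordinates $t_j$ near $\tilde x$, and replace them by $1+p^Nt_j$ with $N$ large. They define a map to $\mathbf T^d_S$ that is étale without boundary near $\tilde x$. So some affinoid neighbourhood $V_i$ of $\tilde x$ is finite étale over a rational subdomain of $\mathbf T^d_S$.

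Choose neighbourhoods $U_i\subset\Omega_i\subset U_i'$ of $\tilde x$ inside $\mathrm{Int}(V_i/S)$. The image of $U_i$ is a neighbourhood of $x$. Since $X$ is compact, finitely many of these suffice.

Consider a rational subdomain $\{|f_j|\le|f_0|\}$ of $\mathbf T^d_S$. On it $|f_0|$ is bounded below, and the $f_j$ are Lipschitz on fibres, uniformly in $s$. So its geometric fibres have radius bounded below independently of $s$. Lemma 3.1, applied to symmetric groups, gives the same for $V_{i,s}$.

The last assertions hold because $V_{ij}\to V_i\times_SV_j$ and $V_{ijl}\to V_i\times_SV_j\times_SV_l$ are finite. ∎

**Lemma 5.3.** *Let $V\to S$ be a smooth map of affinoids, let $U'\subset\mathrm{Int}(V/S)$ be an affinoid subdomain, and let $\varepsilon>0$. There are $f_1,\dots,f_n\in\mathcal O(V)$ with the following property. For every $L$-point $s$ of $S$ and every $b\in\mathcal O(V_s)^\circ$, there are $c_j\in\mathcal O_L$ with $|b-\sum c_jf_j|\le\varepsilon$ on $U'_s$.*

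*Proof.* Choose a closed immersion $x:V\to\mathbf B^M_S$ and $\rho<1$ such that $|x_j|\le\rho$ on $U'$. We claim that there is an integer $c$, independent of $s$, such that $p^c\mathcal O(V_s)^\circ$ lies in the image of $\mathcal O_L\langle x\rangle$.

Geometric points lift along étale coverings. So by (F2) we may assume that $V\to S$ has a flat model $\mathrm{Spf}\,B\to\mathrm{Spf}\,R$ with geometrically reduced fibres. Then $\mathcal O(V_s)^\circ=B\hat\otimes_R\mathcal O_L$. By the open mapping theorem, $p^cB$ lies in the image of $R\langle x\rangle$ for some $c$. This proves the claim.

Now take for the $f_j$ the finitely many functions $p^{-c}x^\alpha$ with $|p|^{-c}\rho^{|\alpha|}>\varepsilon$. ∎

## 6. Proofs of Theorems A and B

**Proposition 6.1 (boundedness).** *There is an affinoid $P$ over $S$ and a $G$-torsor $\mathcal T$ on $\mathcal X_P$ with the following property. For every $L$-point $s$ of $S$, each $G$-torsor on $\mathcal X_s$ is isomorphic to $\mathcal T_c$ for some $c\in P(L)$ over $s$.*

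*Proof.* Fix charts and $e$ as in Lemma 5.2, and $E$ as in Proposition 4.3.

*Step 1: the targets.* Put $K_1=E/G$ and $K_2=(E\times E)/G$, with the diagonal action. Then $E\to K_1$ is a $G$-torsor. Its two pullbacks to $K_2$ are both $E\times E$, which gives an isomorphism $\theta:\mathrm{pr}_1^*E\to\mathrm{pr}_2^*E$.

Choose closed immersions $K_1\subset\mathbf B^a$ and $K_2\subset\mathbf B^a\times\mathbf B^a\times\mathbf B^b$, where the first two components of the second are the two projections.

By (F1), $E$ extends to a torsor on an open neighbourhood $N_1\subset\mathbf A^a$ of $K_1$. Likewise $\theta$ extends to an open neighbourhood $N_2\subset N_1\times N_1\times\mathbf A^b$ of $K_2$.

Choose compact neighbourhoods $M_i\subset N_i$ of $K_i$. The $K_i$ are compact, and polynomials are Lipschitz on bounded sets. So there is an $\varepsilon>0$ such that any point, over any valued field, within distance $\varepsilon$ of a point of $K_i$ lies in $M_i$.

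*Step 2: the parameter space.* Apply Lemma 5.3 with this $\varepsilon$ to all the pairs $U_i'\subset V_i$ and $U'_{ij}\subset V_{ij}$. Consider systems of maps $V_i\to\mathbf A^a$ and $V_{ij}\to\mathbf A^b$ whose coordinates are integral linear combinations of the functions provided by that lemma.

These systems are parametrized by a relative unit polydisc $Q$ over $S$. There are universal maps
$$\varphi_i:V_i\times_SQ\to\mathbf A^a,\qquad \Psi_{ij}=(\varphi_i,\varphi_j,\psi_{ij}):V_{ij}\times_SQ\to\mathbf A^{2a+b}.$$

Where $\Psi_{ij}$ lands in $N_2$, it gives an isomorphism $\theta_{ij}=\Psi_{ij}^*\theta:\varphi_i^*E\to\varphi_j^*E$. Consider the open subset of $V_{ijl}\times_SQ$ on which $\theta_{ij},\theta_{jl},\theta_{il}$ are all defined. Within it, the cocycle identity $\theta_{jl}\theta_{ij}=\theta_{il}$ holds on an open and closed subset.

Define two subsets of $Q$.

- $A$ is the set of $c$ such that, for all indices, $\varphi_i(\Omega_{i,c})\subset M_1$, $\Psi_{ij}(\Omega_{ij,c})\subset M_2$, and the cocycle identity holds on $\Omega_{ijl,c}$.
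- $B$ is the set of $c$ such that, for all indices, $\varphi_i(U_{i,c})\subset N_1$, $\Psi_{ij}(U_{ij,c})\subset N_2$, and the cocycle identity holds on $U_{ijl,c}$.

Clearly $A\subset B$.

The complement of $A$ is a union of images of open subsets of the spaces $\Omega_\bullet\times_SQ$. These spaces are smooth without boundary over $Q$, so the images are open. Hence $A$ is compact.

The complement of $B$ is a finite union of images of closed subsets of the compact spaces $U_\bullet\times_SQ$. Hence $B$ is open.

So finitely many affinoid subdomains of $Q$ contained in $B$ cover $A$. Let $P$ be their disjoint union. The torsors $\varphi_i^*E$ on $U_i\times_SP$, with the isomorphisms $\theta_{ij}$, form a descent datum. It defines $\mathcal T$.

*Step 3: every torsor occurs.* Let $T$ be a torsor on $\mathcal X_s$. By Proposition 4.3, there are equivariant maps $T|_{V_{i,s}}\to E_L$. They induce maps
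$$\varphi^0_i:V_{i,s}\to K_{1,L},\qquad\Psi^0_{ij}=(\varphi_i^0,\varphi_j^0,\psi^0_{ij}):V_{ij,s}\to K_{2,L}.$$
Along these maps, $E$ and $\theta$ pull back to the descent datum of $T$.

By Lemma 5.3, there is a $c\in Q(L)$ over $s$ whose maps $(\varphi^c,\psi^c)$ are within $\varepsilon$ of $(\varphi^0,\psi^0)$ on the $U'_{\bullet,s}$. Let $\tau$ be the coordinate on $\mathbf B^1_L$. Consider the interpolation
$$(1-\tau)(\varphi^0,\psi^0)+\tau(\varphi^c,\psi^c)\quad\text{on}\quad U'_{\bullet,s}\times\mathbf B^1_L.$$

By the choice of $\varepsilon$, the resulting maps land in $M_1$ and $M_2$. The cocycle identity holds at $\tau=0$. Since the disc is connected, it holds everywhere.

Setting $\tau=1$ shows that $c$ lies in $A$, so $c$ lifts to $P$. The interpolation defines a torsor on $\mathcal X_s\times\mathbf B^1_L$ with fibre $T$ at $0$ and fibre $\mathcal T_c$ at $1$. Compare it with the constant family $T$ using Lemma 5.1. This gives $T\cong\mathcal T_c$. ∎

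### Proof of Theorem B

By (3) we may work with torsors on $\mathcal X$. Take a point of $S$. Let $s$ be the geometric point above it with values in the completed algebraic closure $L$ of its residue field.

The affinoid $P_s$ has finitely many connected components. By Proposition 6.1 and Lemma 5.1, the set $H^1(\mathcal X_s,G)$ is finite. By (F1), a set of representatives extends to torsors $T_1,\dots,T_h$ over an affinoid étale neighbourhood $S'$.

Let $R\subset P\times_SS'$ be the set of points where $\mathcal T$ is geometrically isomorphic to none of the $T_i$. By Lemma 5.1 it is open and closed, and hence affinoid. Its fibre over $s$ has no $L$-point, so it is empty. The image of $R$ in $S'$ is therefore a compact set not containing $s$.

Shrink $S'$ so that it is connected and $R$ is empty. By Proposition 6.1, the $T_i$ then represent all torsors on every geometric fibre. By Lemma 5.1, they remain pairwise non-isomorphic. This proves (1).

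Connectedness of $T_{i,s}$ is also independent of $s$, by Lemma 5.1. So the condition that $G$ be a quotient of $\pi_1(X_s^\circ)$ is locally constant on $S$, and hence constant.

The groups $\pi_1(X^\circ_s)$ thus have the same finite quotients. By (1), each has finitely many open subgroups of each index. They are therefore isomorphic [FJ, Prop. 16.10.7]. This proves (2). ∎

### Proof of Theorem A

First work over $C$. We may assume that $U$ is reduced. We use the standard facts on normalization and irreducible components from [Con].

Let $\tilde U\to U$ be the normalization. Morphisms of finite étale covers descend along finite surjections [SGA1, IX.3]. So a torsor on $U$ is determined by its pullback to $\tilde U$ together with an isomorphism on $\tilde U\times_U\tilde U$. The latter space is Zariski open in a proper space, so it has finitely many connected components. Hence there are finitely many such isomorphisms, and we may assume that $U$ is normal and connected.

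A connected finite étale cover of $U$ is then irreducible, so it stays connected over the smooth locus $U^{\rm sm}$. Thus $H^1(U,G)\to H^1(U^{\rm sm},G)$ is injective.

By resolution of singularities [BM], $U^{\rm sm}$ is the complement of a strict normal crossings divisor in a smooth proper space. Now apply Theorem B with $S$ a point.

Finally, let $U$ be defined over a finite extension $K$ of $\mathbf Q_p$. It suffices to show that each fibre of $H^1(U,G)\to H^1(U_{\mathbf C_p},G)$ is finite.

Fix $T$, and let $T'$ be geometrically isomorphic to it. The Galois group of $K$ permutes the finite set $\mathrm{Isom}(T_{\mathbf C_p},T'_{\mathbf C_p})$, whose size does not depend on $T'$. So $T$ and $T'$ become isomorphic over an extension of bounded degree.

There are finitely many such extensions, and they all lie in one finite Galois extension $K'$. The possible $T'$ are then classified by the finite set $H^1(\mathrm{Gal}(K'/K),\mathrm{Aut}(T_{K'}))$. ∎

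## 7. A Bertini theorem for affinoids

We adapt the classical argument with the double incidence variety [Jou].

**Lemma 7.1.** *Let $Y$ be a connected smooth $C$-affinoid of dimension $d\ge2$, and let $\xi:Y\to\mathbf B^M$ be finite and unramified. Let $F$ be the completed residue field of the Gauss point of $\mathbf B^{M+1}$, with coordinates $a_0,\dots,a_M$. Then*
$$H=\{a_0+a_1\xi_1+\dots+a_M\xi_M=0\}\subset Y_F$$
*is non-empty, smooth of dimension $d-1$, and geometrically connected.*

*Proof.* *Smoothness.* The incidence space in $Y\times\mathbf B^{M+1}$ is isomorphic to $Y\times\mathbf B^M$. Its projection to $\mathbf B^{M+1}$ is smooth away from the locus $\sum a_j\,d\xi_j=0$. This locus has dimension $M$, since $\xi$ is unramified. So it has no point above the Gauss point.

*The reduction $\bar Y$ stays connected after removing finitely many points.* Choose a Noether normalization $\pi:Y\to\mathbf B^d$. It is finite, and it is flat because $Y$ is smooth. It suffices to remove $\bar\pi^{-1}(\Sigma)$ for a finite set $\Sigma\subset\mathbf A^d_\kappa$.

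Since $d\ge2$, removing $\Sigma$ from formal affine space does not change its ring of functions. The same then holds for sections of the finite projective module $\mathcal O(Y)$. So the part of $Y$ reducing outside $\bar\pi^{-1}(\Sigma)$ has ring of functions $\mathcal O(Y)$, which has no non-trivial idempotent. Hence $\bar Y-\bar\pi^{-1}(\Sigma)$ is connected.

It follows that any two irreducible components $\bar Y_i$ of $\bar Y$ are joined by a chain in which consecutive members meet in positive dimension.

*The double incidence space.* Let $\mathfrak Y=\mathrm{Spf}\,\mathcal O(Y)^\circ$. Let $\mathfrak J\subset\mathfrak Y\times\mathfrak Y\times\hat{\mathbf A}^{M+1}$ consist of the triples $(y,y',a)$ such that $\bar\xi(y)\ne\bar\xi(y')$ and both points lie on the hyperplane $a$. It is a bundle of affine spaces over an open subset of $\mathfrak Y\times\mathfrak Y$. So it is flat over $\mathcal O_C$, with reduced special fibre $\bar J$.

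Modulo each power of $p$, the map $\mathcal O_C\langle a\rangle\to\mathcal O_F$ is a localization. So the base change $\mathfrak J_F$ is flat over $\mathcal O_F$. Its special fibre is the generic fibre $\bar J_\eta$ of $\bar J\to\mathbf A^{M+1}_\kappa$, which is reduced.

Since $\bar\xi$ is finite, the generic hyperplane meets every positive-dimensional closed subvariety of $\bar Y$. It meets each $\bar Y_i$ in dimension $d-1\ge1$. So $\bar J_\eta$ is the union of non-empty irreducible pieces $\bar J_{ij}$, one over each $\bar Y_i\times\bar Y_j$.

If $\dim(\bar Y_i\cap\bar Y_{i'})\ge1$, then $\bar J_{ij}$ meets $\bar J_{i'j}$, and $\bar J_{ji}$ meets $\bar J_{ji'}$. Therefore $\bar J_\eta$ is connected. A flat formal scheme with reduced connected special fibre has connected generic fibre. So the generic fibre of $\mathfrak J_F$ is a non-empty connected subspace of $H\times_FH$.

*Conclusion.* Over the completed algebraic closure of $F$, each connected component of $H$ has dimension at least $1$ and is finite over $\mathbf B^M$. By (F2), $\bar\xi$ takes infinitely many values on it. So every product of two components meets the generic fibre of $\mathfrak J_F$. Hence $H\times_FH$ is connected.

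If $H$ had several geometric components $H_i$, then $\coprod_iH_i\times H_i$ would descend to a non-empty proper open and closed subset of $H\times_FH$. So $H$ is geometrically connected. ∎

## 8. Proof of Theorem C

Proper curves are algebraic, so assume $d\ge2$. We first prove the bound $c\,p^{2d\delta(G)}$, with $c$ independent of $G$.

### Step 1: choices independent of $G$

Choose a model $\mathfrak X$ with projective special fibre $X_0$. By (F2), after a finite modification we may assume that $X_0$ is reduced, of pure dimension $d$. Write $\mathfrak X_N=\mathfrak X\otimes\mathcal O_C/p^N$.

Choose a very ample line bundle $\mathscr L$ on $X_0$ with $H^i(X_0,\mathscr L^n)=0$ for all $i,n>0$. By finite presentation, it lifts modulo some element of the maximal ideal of $\mathcal O_C$. Raising the transition functions to a large $p$-power shows that a power of $\mathscr L$ lifts to $\mathfrak X_1$. Replace $\mathscr L$ by that power.

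Since $(1+ph)^{p^N}\equiv1\pmod{p^N}$, the same argument shows that $\mathscr L^{p^N}$ lifts to $\mathfrak X_N$ for every $N$.

Choose finitely many sections $s$ of $\mathscr L$ with no common zero. We require that none of them vanish identically on a component of $X_0$ or of its singular locus. Each $s$ defines an affine open $\mathfrak V=\{s\ne0\}\subset\mathfrak X$, with generic fibre $V$.

The scheme $X_0$ is smooth at the generic points of $\{s=0\}$. So there is an affine open $\mathfrak U\subset\mathfrak X$ containing these points, with an étale map $t:\mathfrak U\to\hat{\mathbf A}^d$, on whose special fibre $\mathscr L$ is trivial. By Hensel's lemma, its generic fibre $\mathfrak U_\eta$ has radius $\ge|p|$.

The connected components $V'$ of the various $V$ form a finite covering of $X$. Their pairwise intersections have finitely many components. Choose base points and paths; then each component of an intersection gives one loop.

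These loops and the images of the groups $\pi_1(V')$ generate $\pi_1(X)$. Indeed, if a point in the fibre of a finite étale cover is fixed by all of them, it extends to sections over the $V'$ that agree on the overlaps.

It therefore suffices to prove the following.

**Claim.** *Let $Y$ be a $G$-torsor on $X$. The image of each $\pi_1(V')$ in $G$ lies in a subgroup generated by at most $c\,p^{2d\delta(G)}$ elements, where $c$ depends only on the choices above.*

### Step 2: a generic affinoid curve

Fix $s$. Put $N=2\delta(G)+4$ and $n=p^N$. Choose a lift of $\mathscr L^n$ to $\mathfrak X_N$.

By cohomology and base change, a basis of $H^0(X_0,\mathscr L^n)$ lifts to sections $x_0,\dots,x_M$ over $\mathfrak X_N$. We arrange that $x_0$ lifts $s^n$. Lift the functions $x_j/x_0$ to $\xi_j\in\mathcal O(\mathfrak V)$. They define a closed immersion $\xi:V\to\mathbf B^M$.

Apply Lemma 7.1 successively $d-1$ times, each time passing to the completed algebraic closure of the new field. We obtain an extension $C'/C$ and linear forms $\ell_i=\sum_ja_{ij}x_j$ for $1\le i\le d-1$. Their coefficients lie in $\mathcal O_{C'}$, and have residues algebraically independent over $\kappa$.

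Let $\mathfrak Z_V\subset\mathfrak V_{\mathcal O_{C'}}$ be defined by the equations $\ell_i(1,\xi)=0$. Its generic fibre $Z_V$ is a smooth curve.

Lemma 7.1 applies to every connected finite étale cover of $V'$, with the same fields and linear forms. So $Z_V\cap V'_{C'}$ is connected, and
$$\pi_1(Z_V\cap V'_{C'})\longrightarrow\pi_1(V')\quad\text{is surjective.}\tag{4}$$

### Step 3: completing the curve

From now on we work over $C'$. Let $Z_N\subset\mathfrak X_N$ and $Z_0\subset X_0$ be the zero schemes of the $\ell_i$. Since the coefficients are generic:

- the $\ell_i$ form a regular sequence on $X_0$;
- the projective curve $Z_0$ is smooth where it meets $\mathfrak U$;
- $Z_0$ avoids $\{s=0\}-\mathfrak U$, which has dimension at most $d-2$.

So $Z_0$ is covered by $\mathfrak V$ and $\mathfrak U$.

Lift the equations of $Z_N$ arbitrarily to $\mathfrak U$. They define a closed formal subscheme $\mathfrak Z_U\subset\mathfrak U$. Both $\mathfrak Z_V$ and $\mathfrak Z_U$ are flat over $\mathcal O_{C'}$, since they are cut out by lifts of a regular sequence. In particular $\mathfrak Z_U$ is smooth.

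Over $\mathfrak U\cap\mathfrak V$, they are two smooth lifts of the same affine open subscheme of $Z_N$. So there is an isomorphism between them that is the identity modulo $p^N$. Glue along this isomorphism.

The result is a proper flat formal curve $\mathfrak Z$ with special fibre $Z_0$. Its generic fibre $Z=Z_V\cup Z_U$ is a smooth proper curve, and hence is algebraic.

By semicontinuity and the Koszul resolution of $\mathcal O_{Z_0}$,
$$h^1(Z,\mathcal O)\le h^1(Z_0,\mathcal O)\le\sum_{j=0}^{d-1}\binom{d-1}{j}\,h^{1+j}(X_0,\mathscr L^{-jn})\le c_1n^d.\tag{5}$$
The last inequality uses the standard bound $h^i(X_0,\mathscr L^{-q})=O(q^d)$. The constant $c_1$ depends only on $X_0$ and $\mathscr L$.

### Step 4: extending the torsor

The inclusions of $\mathfrak Z_V$ and $\mathfrak Z_U$ in $\mathfrak X$ need not agree on the overlap $\mathfrak W=\mathfrak Z_V\cap\mathfrak Z_U\subset\mathfrak Z$. They give two maps $f,g:\mathfrak W\to\mathfrak U$ that are congruent modulo $p^N$. We show that $f^*Y\cong g^*Y$.

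Put $h=g^*t-f^*t$, so that $\|h\|\le|p|^N$. By Corollary 3.2, $Y|_{\mathfrak U_\eta}$ has radius $\ge|p|^{N-1}$. Let $\tilde f:f^*Y\to Y$ be the projection. By (1), the series
$$b\longmapsto\sum_\alpha\tilde f^*(\partial^{[\alpha]}b)\,h^\alpha$$
converges. It defines a continuous $G$-equivariant ring homomorphism $\mathcal O(Y|_{\mathfrak U_\eta})\to\mathcal O(f^*Y)$.

The operators $\partial^{[\alpha]}$ preserve $\mathcal O(\mathfrak U)$. So on $\mathcal O(\mathfrak U)$ this homomorphism is congruent to $g^*$ modulo $p$, and it sends $t$ to $g^*t$. Since $t$ is étale, it equals $g^*$ on $\mathcal O(\mathfrak U)$. It therefore gives an isomorphism $f^*Y\cong g^*Y$.

Consequently $Y|_{Z_V}$ and $Y|_{Z_U}$ glue to a $G$-torsor on $Z$. Consider the component of $Z$ containing $Z_V\cap V'_{C'}$. It is a smooth projective curve in characteristic zero, so its fundamental group is generated by at most $2h^1(Z,\mathcal O)$ elements.

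By (4), the image of this group in $G$ contains the image of $\pi_1(V')$, after conjugation. By (5), it is generated by at most $2c_1p^{4d}\,p^{2d\delta(G)}$ elements. This proves the Claim.

### Step 5: conclusion

We have shown that every finite quotient $G$ of $\pi_1(X)$ is generated by at most $c\,p^{2d\delta(G)}$ elements.

The group $\Phi(O_p(G))$ lies in the Frattini subgroup of $G$. So $G$ and $G/\Phi(O_p(G))$ need the same number of generators. Moreover,
$$\delta\big(G/\Phi(O_p(G))\big)\le\delta\big(G/O_p(G)\big)+1.$$
This gives the stated bound, with $c_X=c\,p^{2d}$.

The condition $\delta(G/O_p(G))\le a$ is preserved by quotients and subdirect products. A profinite group whose finite quotients have boundedly many generators is finitely generated. This proves assertion (1) of the theorem.

Finally, $\delta(S_n)\le\log_pn$, and the same bound holds for all subgroups of finite products of copies of $S_n$. So all continuous homomorphisms $\pi_1(X)\to S_n$ factor through one quotient with at most $c_Xn^{2d}$ generators. This proves assertion (2). ∎

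## References

- [AHLS] P. Achinger, K. Hübner, M. Lara, J. Stix, *Tame fundamental groups of rigid spaces*, arXiv:2608.12601.
- [Ber] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
- [BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
- [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Formal and rigid geometry IV. The reduced fibre theorem*, Invent. Math. 119 (1995).
- [BM] E. Bierstone, P. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997).
- [Con] B. Conrad, *Irreducible components of rigid spaces*, Ann. Inst. Fourier 49 (1999).
- [DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic adic spaces: some foundational results*, in *p-adic Hodge Theory, Singular Varieties, and Non-Abelian Aspects*, Simons Symposia, Springer, 2023.
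- [DR] B. Dwork, P. Robba, *On natural radii of p-adic convergence*, Trans. Amer. Math. Soc. 256 (1979).
- [EGA] A. Grothendieck, *Éléments de géométrie algébrique III, seconde partie*, Publ. Math. IHÉS 17 (1963).
- [FJ] M. Fried, M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.
- [FKT] C. Favre, J. Kiwi, E. Trucco, *A non-archimedean Montel's theorem*, Compos. Math. 148 (2012).
- [HL] D. Hansen, S. Li, *Line bundles on rigid varieties and Hodge symmetry*, Math. Z. 296 (2020).
- [Hör] L. Hörmander, *Generators for some rings of analytic functions*, Bull. Amer. Math. Soc. 73 (1967).
- [Jou] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.
- [Kie] R. Kiehl, *Der Endlichkeitssatz für eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie*, Invent. Math. 2 (1967).
- [Li] S. Li, *On rigid varieties with projective reduction*, J. Algebraic Geom. 29 (2020).
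- [Lüt] W. Lütkebohmert, *Riemann's existence problem for a p-adic field*, Invent. Math. 111 (1993).
- [Sch12] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
- [Sch13] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).
- [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224, Springer, 1971.
- [SW] P. Scholze, J. Weinstein, *Berkeley Lectures on p-adic Geometry*, Princeton University Press, 2020.
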